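# Potts Order–Disorder Correlations and the Knizhnik–Zamolodchikov Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the scaling limits of the joint correlations of spin and disorder variables in the critical three-state Potts model on the square lattice, in Jordan domains with fixed boundary spins. They are given by one solution of the $\mathfrak{sl}_2$ Knizhnik–Zamolodchikov equations at level three, up to explicit algebraic factors. This confirms a prediction of Zamolodchikov and Fateev, and is the Potts counterpart of the Ising spin–disorder formulas of Chelkak, Hongler and Izyurov. As an application, we obtain the holomorphic parafermion of spin $2/3$.

## 1. Potts model and parafermions

The three-state Potts model assigns a cube root of unity to each vertex of a graph and favors agreement between neighbors. On the square lattice, its critical point is fixed by Kramers–Wannier duality. This duality exchanges the spin $\sigma$ with a disorder variable $\mu$, the endpoint of a line across which the colors are rotated [KC, FK].

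Soon after the birth of Conformal Field Theory, Dotsenko [Do] identified the critical model with a theory of central charge $4/5$. In 1985, Zamolodchikov and Fateev [ZF1] proposed a description that treats order and disorder together. Once multiplied by exponentials of a free boson, the fields $\sigma,\mu,\bar\mu,\bar\sigma$ should be the four entries of the $SU(2)$ Wess–Zumino–Witten field at level three. Their correlations should therefore solve the Knizhnik–Zamolodchikov (KZ) equations [KZ], and the fusion of $\sigma$ with $\mu$ should contain a holomorphic field of spin $2/3$.

For the Ising model, the analogous statements are theorems of Chelkak, Hongler and Izyurov [CHI1, CHI2]. Their proofs rest on a discrete holomorphic fermion that is determined by a boundary value problem. No such tool is known with three colors.

The Fortuin–Kasteleyn (FK) loops of the model were recently shown to converge to a Conformal Loop Ensemble (CLE) [OAI]. Exact CLE formulas are known for three bulk points on the sphere [ACSW], two bulk points in the disk [JSW] and four boundary points [Cai]. For cluster weight four, multipoint formulas come from the free field [CX]. To our knowledge, the Zamolodchikov–Fateev prediction has remained open. Mixed correlations are complex numbers that depend on how the clusters wind around the marked points, so they are not connection probabilities.

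In this paper, we compute them for any number of points. We borrow the main idea from Hongler and Kytölä [HK]. To evaluate an Ising correlation with fixed/free boundary conditions, they cut the domain along the FK interface. This gives an SLE expectation of simpler correlations, which they compute with a martingale suggested by Conformal Field Theory. In our case the simpler correlations are themselves unknown, and the same decomposition becomes an equation that determines them.

We rely on three groups of results, stated in Section 2.4:

- crossing estimates for the FK model;
- the convergence of the full-plane FK loops, proved in the preprint [OAI];
- known properties of SLE and CLE.

## 2. Main result

### 2.1. Statement of the main theorem

Split $\{1,\dots,n\}$ into a set $\mathsf S$ of spins and a set $\mathsf M$ of disorders, and fix charges $\epsilon_j=\pm1$. Write $Q_{\mathsf S}$ and $Q_{\mathsf M}$ for the total charges of the two sets. Define $e\in\{\pm1\}^{2n}$ by
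$$(e_{2j-1},e_{2j})=(\epsilon_j,-\epsilon_j)\ \text{ for } j\in\mathsf S,\qquad (e_{2j-1},e_{2j})=(\epsilon_j,\epsilon_j)\ \text{ for } j\in\mathsf M .$$
Let $m_\delta$ be the magnetization at the center of the unit disk, with mesh $\delta$ and fixed boundary spins. For $z_j\in\mathbb H$, write $y_j=\operatorname{Im}z_j$.

**Theorem 1.** *Let $\Omega_\delta$ approximate a bounded Jordan domain $\Omega$, let $z_1,\dots,z_n\in\Omega$ be distinct, and suppose that $3\mid Q_{\mathsf M}$. Let $\varphi:\Omega\to\mathbb H$ be a conformal map such that the $\operatorname{Re}\varphi(z_j)$ are distinct. Then*
$$m_\delta^{-n}\,\mathbb E_{\Omega_\delta}\Big[\prod_{j\in\mathsf S}\sigma_{z_j}^{\epsilon_j}\prod_{k\in\mathsf M}\mu_{z_k}^{\epsilon_k}\Big]\ \underset{\delta\to0}{\longrightarrow}\ \prod_j|\varphi'(z_j)|^{2/15}\;\mathcal C(\varphi(z_1),\dots,\varphi(z_n)).$$
*If $Q_{\mathsf M}=0$, then*
$$\mathcal C(z)=\Psi(z;e)\prod_{j\in\mathsf S}\frac{\epsilon_j}{2}(2y_j)^{1/6}\prod_{k\in\mathsf M}\frac{\epsilon_k}{2i}(2y_k)^{-1/6}\prod_{j<l}\exp\Big(\frac{\epsilon_j\epsilon_l}{3}L_{jl}\Big).\tag{2.1}$$
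*Here $\Psi$ is the KZ solution of Section 2.3. For a pair of points located at $z,z'$, the quantity $L_{jl}$ equals:*

- *$\log|z-\bar z'|-\log|z-z'|$ for two spins;*
- *$-\log|(z-z')(z-\bar z')|$ for two disorders;*
- *$-i\operatorname{Arg}[(z-z')(z-\bar z')]$ for a spin at $z$ and a disorder at $z'$.*

*For the other values of $Q_{\mathsf M}$, the function $\mathcal C$ is obtained from $\Psi$ by the limit (5.2).*

The values $\Psi(z;e)$ in (2.1) determine $\Psi$. Hence the correlations with $Q_{\mathsf M}=0$ satisfy a closed first-order differential system. Duality gives the corresponding theorem for free boundary conditions. The case $n=1$ gives $m_\delta=\delta^{2/15+o(1)}$; we do not prove a pure power law.

### 2.2. Domains, spins and disorders

A discrete domain $\Omega_\delta$ is a simply connected union of faces of $\delta\mathbb Z^2$. It *approximates* $\Omega$ if, for small $\delta$, it contains any given compact subset of $\Omega$ and lies in any given neighborhood of $\overline\Omega$. Spins are placed at the nearest vertex and disorders at the nearest face.

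Let $\omega=e^{2\pi i/3}$. A configuration takes values in $\{1,\omega,\omega^2\}$ and equals $1$ on the boundary. Its weight is $(1+\sqrt3)^{\#\text{satisfied edges}}$, where an edge is satisfied if its two spins agree.

For $k\in\mathsf M$, draw a line from $\varphi(z_k)$ vertically to a height above all marked points, and then to a common endpoint at that height. Pull these lines back and approximate them by dual paths. An edge $vv'$ that crosses the $k$-th line counterclockwise around $z_k$ is now satisfied if $\sigma_{v'}=\omega^{\epsilon_k}\sigma_v$; the rotations of several lines multiply.

The correlation in Theorem 1 is the sum of $\prod_{\mathsf S}\sigma_{z_j}^{\epsilon_j}$ against these modified weights, divided by the unmodified partition function. Other choices of lines change it by a cube root of unity.

### 2.3. The KZ equations

Let $V$ be the space of polynomials in $x_1,\dots,x_{2n}$ of degree at most one in each variable. Let $\Omega_{\alpha\beta}+\frac12$ be the operator that exchanges $x_\alpha$ and $x_\beta$. The KZ equations for a $V$-valued function of $w_1,\dots,w_{2n}$ are the integrable system
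$$5\,\frac{\partial\Psi}{\partial w_\alpha}=\sum_{\beta\ne\alpha}\frac{\Omega_{\alpha\beta}}{w_\alpha-w_\beta}\,\Psi.\tag{2.2}$$
We take $w_{2j-1}=z_j$ and $w_{2j}=\bar z_j$, and set
$$\tilde\Psi=\Psi\prod_j(2y_j)^{3/10},\qquad \mathbf s(x)=\prod_j(x_{2j-1}-x_{2j}).$$
Then $\Psi(z;x)$ is the unique solution, on configurations of distinct points of $\mathbb H$, such that $\tilde\Psi\to\mathbf s$ when the $z_j$ tend to distinct real points. It is constructed in Section 6.

We use the standard local theory of (2.2) [YT].

**Local form.** Consider a point where some disjoint pairs $w_\alpha,w_\beta$ coincide, and no other variables do. Nearby, every solution is uniquely a sum of solutions
$$f\cdot\prod(w_\alpha-w_\beta)^{\lambda_{\alpha\beta}},\qquad\lambda_{\alpha\beta}\in\{-\tfrac3{10},\tfrac1{10}\},$$
with $f$ holomorphic. Each $f$ is determined by its value at the point. This value can be any vector that is antisymmetric in the pairs with exponent $-\frac3{10}$ and symmetric in the other coinciding pairs.

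The operator $\Omega_{\gamma\alpha}+\Omega_{\gamma\beta}$ kills vectors antisymmetric in $\alpha,\beta$. So for the exponent $-\frac3{10}$, the leading coefficient on $\{w_\alpha=w_\beta\}$ is $(x_\alpha-x_\beta)$ times a solution in the remaining variables.

### 2.4. FK model, SLE and CLE

We use the critical FK model with $q=3$, together with the FKG inequality, the domain Markov property and self-duality. Its loops are the boundaries of the $\delta/4$-neighborhoods of the open clusters, in the sup norm. In a wired domain, all outside edges are regarded as open.

Throughout, $\kappa=24/5$ and CLE means nested CLE$(\kappa)$. A loop *surrounds* a point if its winding number there is nonzero. We write $\operatorname{crad}$ for the conformal radius. Points are *$s$-separated* if their pairwise hyperbolic distances are at least $s$.

**(R1)** [DST, DM] Open and dual crossings of a fixed shape, at macroscopic distance from the boundary, have probability bounded below, uniformly in the scale and the boundary condition. The probability of an event in $B(0,R)$ changes by at most a constant factor with the boundary condition on $B(0,2R)$.

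**(R2)** [OAI, Theorem 1.1(ii)] The loops of the infinite-volume model converge in law to whole-plane CLE. Two collections are close if their loops of non-negligible spherical diameter can be matched one-to-one, with matched loops uniformly close as unoriented curves.

**(R3)** CLE is conformally invariant and locally finite [Sh, MS]. In the whole plane, condition on the outermost loop that surrounds $z$ and lies in a given bounded Jordan domain. The loops in its complementary component containing $z$ then form a CLE [GMQ]. In the unit disk, the outermost loop around $0$ meets $B(0,r)$ with probability $r^{2/15+o(1)}$ [SSW].

**(R4)** [Sh, MW1] A CLE in $\mathbb H$ is explored by an SLE$(\kappa;\kappa-6)$ from $0$ to $\infty$, with force point $0^-$ or $0^+$. Let $g_t:H_t\to\mathbb H$ be its Loewner maps, $a_t$ its driving function and $b_t$ its force point. At a stopping time $\tau$ with $a_\tau\neq b_\tau$, it is tracing an outermost loop $\ell$. The rest of $\ell$ is a chordal SLE$(\kappa)$, denoted by $\lambda$, from the tip to $g_\tau^{-1}(b_\tau)$ in $H_\tau$. Given these curves, the components of $H_\tau\setminus\lambda$ contain independent CLEs. No other loop except $\ell$ surrounds a point of $H_\tau$.

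**(R5)** Chordal SLE$(\kappa)$ swallows its complementary components at distinct finite times [RS, DMS]. As $z$ is swallowed, $\arg(g_t(z)-a_t)$ tends to $0$ or $\pi$, according as $z$ lies to the right or the left of the curve [Sc]. With positive probability, the curve follows a given simple path closely until it hits the boundary or its target [MWu]. Finally, let $U_j$ be the component containing $z_j$. For $s$-separated points, [RZ, Theorem 1.1] and Koebe's theorem give
$$\mathbb P\big[\operatorname{crad}(z_j,U_j)\le t_j\operatorname{crad}(z_j,\mathbb H)\ \ \forall j\big]\le C(n,s)\prod_jt_j^{2/5}.\tag{2.3}$$

### 2.5. Features of the proof

- Mixed correlations become products of traces over the FK loops, in a group of order $27$. Products of $SL_2$ traces were used for double dimers and CLE$(4)$ by Kenyon [Ken] and Dubédat [Du].
- The martingale observable is $\Psi$ evaluated at $x_\alpha=\pm\sqrt{w_\alpha}$. This guess is motivated by the twisted sector of [ZF2], and it is verified by a direct computation.
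- As in [Du, MW2], we run a martingale along the CLE exploration. Here one step of the exploration gives a strict contraction.

### 2.6. Structure of the paper

Section 3 gives two applications. Section 4 reduces Theorem 1 to a key theorem and a convergence statement. Section 5 derives the key theorem from two ingredients, which are proved in Sections 7 and 8 using the properties of $\Psi$ from Section 6. The convergence statement is proved in Section 9.

## 3. Applications

### 3.1. Two-point functions

Let $n=2$ and $\chi=4y_1y_2/|z_1-\bar z_2|^2$.  Write
$$\tilde\Psi=(1-\chi)^{1/10}\big[f(\chi)(x_1-x_2)(x_3-x_4)+g(\chi)(x_1-x_3)(x_2-x_4)\big].$$
Then (2.2) becomes $5f'=-g/\chi$ and $5g'=2g/\chi+(f+2g)/(1-\chi)$. Hence
$$f={}_2F_1\big(\tfrac15,-\tfrac15;\tfrac35;\chi\big),\qquad g=\tfrac{\chi}{3}(1-\chi)^{-2/5}\,{}_2F_1\big(\tfrac25,\tfrac45;\tfrac85;\chi\big).\tag{3.1}$$
For example, two spins of equal charge give $\mathcal C=(4y_1y_2)^{-2/15}(1-\chi)^{-1/15}f(\chi)$. Two-point functions of CLE for general $\kappa$ are computed in [JSW].

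### 3.2. The holomorphic parafermion

**Corollary 2.** *Suppose that $Q_{\mathsf M}=0$, that $z_2=u$ is a disorder of charge $1$, and that $z_1=u+re^{i\theta}$ is a spin of charge $1$. Then*
$$\lim_{r\to0}r^{-2/5}\int_{-3\pi/2}^{\pi/2}e^{-2i\theta/3}\,\mathcal C(z)\,d\theta=K\prod_{\alpha\ge5}(u-w_\alpha)^{-e_\alpha/3}\sum_{\alpha\ge5:\ e_\alpha=-1}\frac{\Psi(z_3,\dots,z_n;e^{\alpha})}{u-w_\alpha}.$$
*Here $e^\alpha$ is $(e_5,\dots,e_{2n})$ with $e_\alpha$ changed to $+1$, and $K\neq0$ is locally independent of $u$. In particular, the limit is holomorphic in $u$.*

Changing one $e_\alpha$ turns a spin into a disorder or conversely, so this is the Ward identity of [ZF1]. The fusion is performed after the scaling limit. We make no claim about the product of a spin and a disorder at adjacent lattice sites.

*Proof.* Apply the local form at $w_1=w_3$, $w_2=w_4$. Since $\Psi$ is single-valued, $\Psi=r^{-3/5}\Psi_0+r^{1/5}\Psi_1$ with $\Psi_0,\Psi_1$ analytic.

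At $r=0$, the function $\Psi_0$ is $(x_1-x_3)(x_2-x_4)$ times a solution in $z_3,\dots,z_n$. Sending these points to the real line and using (3.1), we identify this value as
$$v_0=\tfrac{\sqrt5-1}{2}\,(x_1-x_3)(x_2-x_4)\,\Psi(z_3,\dots,z_n;\cdot).$$
Since $e_1=e_3$, the function $\Psi_0(e)$ vanishes on $\{w_1=w_3\}$. By (2.2), its coefficient of $w_1-w_3$ at $r=0$ is
$$\frac13\sum_{\alpha\ge5}\frac{(\Omega_{1\alpha}v_0)(e)}{u-w_\alpha},$$
which is a nonzero multiple of the sum in the statement.

The other factors of (2.1) give a constant times $e^{-i\theta/3}\prod_{\alpha\ge5}(u-w_\alpha)^{-e_\alpha/3}(1+O(r))$. The leading term of $\Psi_1$ integrates to zero, and the remaining errors are $O(r^{6/5})$. ∎

## 4. Proof of the main result

### 4.1. Loop representation

Let $Z,X$ be the $3\times3$ clock and shift matrices, with $ZX=\omega XZ$. For an element $g=\omega^cX^bZ^a$ of the group they generate, set $[g]=\omega^c$ and $\operatorname{tr}g=\frac13\operatorname{Tr}g$. Thus $\operatorname{tr}g=[g]$ if $a\equiv b\equiv0 \pmod 3$, and $\operatorname{tr}g=0$ otherwise.

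We multiply paths from left to right. A representation $\rho$ of the fundamental group of $\Omega\setminus\{z_1,\dots,z_n\}$ is *admissible* if it sends a counterclockwise turn around $z_j$ to a power of $\omega$ times $Z^{\epsilon_j}$ for $j\in\mathsf S$, and times $X^{\epsilon_j}$ for $j\in\mathsf M$. Two admissible representations differ by a scalar character.

Orient every loop so that the primal side is on its right. With fixed (wired) boundary conditions, the outermost loops are counterclockwise, and orientations alternate with the depth. With free boundary conditions, all orientations are reversed. We orient CLE loops by the same rule.

Complete the lines of Section 2.2 by joining each spin to the boundary, vertically downwards in $\mathbb H$. Let $\rho_0$ record a factor $Z^{\epsilon_j}$ or $X^{\epsilon_j}$ at each counterclockwise crossing of the $j$-th line.

**Lemma 3.** *The correlation of Section 2.2 is the wired FK expectation of $W_0=\prod_\ell\operatorname{tr}\rho_0(\ell)$.*

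*Proof.* Expand $\prod_{\text{edges}}(1+\sqrt3\,\mathbf 1_{\text{satisfied}})$. A cluster has a coloring $\omega^{\mathsf b}$ that satisfies all its edges exactly when each of its holes has disorder charge $0$ modulo $3$. For a cluster away from the boundary, the sum over its three colorings vanishes unless its spin charge is $0$ modulo $3$.

Together, these conditions say that every loop encloses zero charge of both kinds, that is, $W_0\ne0$. When they hold, the configuration contributes its FK weight times $\prod_{\mathsf S}\omega^{\epsilon_j\mathsf b(z_j)}$, where $\mathsf b=0$ on the boundary.

In that case, commuting the matrices gives $\operatorname{tr}\rho_0(\ell)=\omega^{-\sum\pm\epsilon_j\mathsf b}$. The sum is over the signed crossings of $\ell$ with the spin lines, and $\mathsf b$ is read on the adjacent cluster. Spin lines do not meet disorder lines, so $\mathsf b$ is constant on each segment of a spin line inside a thickened cluster. Entries and exits therefore cancel, except for the first exit and the last entry. These contribute $\omega^{\epsilon_j\mathsf b(z_j)}$ and $1$. ∎

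### 4.2. From the lattice to CLE

Let $N=(N_j)$ be disjoint convex open neighborhoods of the marked points. Call a loop *large* if it lies in none of them. Let $W_N$ be the product of $\operatorname{tr}\rho(\ell)$ over the large loops, times the indicator of the following event:

- in the fixed case, the large loops have total winding number $0$ around each spin and $1$ around each disorder;
- in the free case, these numbers are $-1$ and $0$.

Write $W_r$ when $N_j=B(z_j,r)$. For $r\le1$, let $p(r)$ be the probability that the outermost CLE loop around $0$ in the unit disk lies in $B(0,r)$. Set $p(r)=1$ for $r>1$.

A function $f_\Omega(z,\rho)$ is *covariant* if $\hat f=f\prod_j\operatorname{crad}(z_j,\Omega)^{2/15}$ is conformally invariant. The symbol $*$ stands for "fix" or "free".

**Proposition 4.** *The function $p$ is regularly varying at $0$ with index $2/15$. There are covariant functions $G^*$ such that:*

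1. *In every simply connected domain $\Omega\ne\mathbb C$, we have $p(r)^{-n}\mathbb E^*_\Omega[W_r]\to G^*_\Omega(z,\rho)$ as $r\to0$.*
2. *In the setting of Theorem 1, we have $m_\delta^{-n}\mathbb E_{\Omega_\delta}[W_0]\to G^{\rm fix}_\Omega(z,\rho_0)$.*
3. *If the disks $B(z_j,R_j)\subset\Omega$ are disjoint, then $\mathbb E^*_\Omega|W_r|\le\prod_jp(2r/R_j)$.*

The proof is in Section 9. We record three consequences.

- The function $\hat G^*$ is bounded on $s$-separated configurations.
- Looking at the outermost loops shows that $G^{\rm fix}=0$ unless $3\mid Q_{\mathsf M}$, and $G^{\rm free}=0$ unless $3\mid Q_{\mathsf S}$.
- We have $\hat G^{\rm fix}=1$ for a single spin, and $\hat G^{\rm free}=1$ for a single disorder.

### 4.3. The key theorem

Normalize a configuration in $\mathbb H$ so that a lowest marked point is $i$. Apply (R4), with $\tau$ the exit time from $B(0,1/2)$. Use the force point $0^-$ in the fixed case and $0^+$ in the free case. Each component $U$ of $H_\tau\setminus\lambda$ gets a type $*(U)$: fixed on the right of $\lambda$, and free on its left.

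Consider the equation
$$f^*_{\mathbb H}(z,\rho)=\mathbb E\Big[\operatorname{tr}\rho(\ell)\prod_Uf_U^{*(U)}(z\cap U,\rho|_U)\Big],\tag{4.1}$$
where components without marked points contribute $1$.

**Lemma 5.** *The functions $G^*$ satisfy (4.1).*

*Proof.* By (R4), the identity holds for $\mathbb E^*[W_r]$, with the same disks $B(z_j,r)$ in every term. Divide by $p(r)^n$. Regular variation gives $p(2r/R)\le Cp(r)R^{-1/5}$ for $R\le1$. By Proposition 4(3), the integrand is then at most $C\prod_j\operatorname{crad}(z_j,U_j)^{-1/5}$. This is integrable by (2.3), applied in $H_\tau$, so we can let $r\to0$. ∎

**Theorem 6 (key theorem).** *There are covariant functions $\Phi^*$ that satisfy (4.1) and the three properties listed after Proposition 4. When $Q_{\mathsf M}=0$, the function $\Phi^{\rm fix}_{\mathbb H}(z,\rho_0)$ equals (2.1).*

### 4.4. Identification of the limit

*Proof of Theorem 1.* By Lemma 3 and Proposition 4, it suffices to show that $\Delta^*=G^*-\Phi^*$ vanishes. This holds for $n=1$. Let $n\ge2$, assume it for fewer points, and fix $s>0$.

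**Reduction to one component.** Let $\mathcal T$ be the event that all marked points lie in one component $U$. By (4.1) and the induction hypothesis,
$$|\Delta^*_{\mathbb H}|\le\mathbb E\big[|\Delta^{*(U)}_U|;\mathcal T\big].\tag{4.2}$$
Points that are $s$-separated remain so in $U$.

**A comparison function.** Since $n\ge2$, we can choose signs $\epsilon'_j$ whose sum is divisible by $3$. Let $\Lambda^*$ be the sum of two functions $G^*$:

- the one in which all points are spins, with monodromies $Z^{\epsilon'_j}$;
- the one in which all points are disorders, with monodromies $X^{\epsilon'_j}$.

In both terms, all traces are $0$ or $1$.

For spins alone, $W_0=1$ when every spin is connected to the boundary. The FKG inequality and Proposition 4 then give $\hat G^{\rm fix}\ge1$, for any set of spins. Symmetrically, $\hat G^{\rm free}\ge1$ for disorders alone. Hence $1\le\hat\Lambda^*\le C(s)$ on $s$-separated configurations.

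**Loss of mass.** Let $\mathcal V$ be the union of $\{0\le\operatorname{Im}z<1\}$ and the open hyperbolic ball of radius $s$ around $i$. It contains no marked point other than $i$.

By (R5), there is a probability $c(s)>0$ that $\lambda$ stays in a bounded part of $\mathcal V$ and disconnects $i$ from $\infty$, while $\ell$ does not surround $i$. Indeed, it suffices that $\lambda$ passes over $i$, hits the real line, and comes back over $i$. On this event, $\mathcal T$ fails and all marked points lie in components of the original type.

Conformal radii decrease in subdomains. Lemma 5 and the lower bounds above therefore give
$$\Lambda^*_{\mathbb H}\ge\mathbb E\big[\Lambda_U^{*(U)};\mathcal T\big]+c(s)\prod_j(2y_j)^{-2/15}.$$
Consequently, $\mathbb E[\Lambda_U^{*(U)};\mathcal T]\le(1-c')\Lambda^*_{\mathbb H}$ with $c'=c'(s)>0$.

**Conclusion.** Let $\Theta<\infty$ be the supremum of $|\Delta^*|/\Lambda^*$ over both types, all $s$-separated configurations and all admissible $\rho$. By (4.2), $\Theta\le(1-c')\Theta$. Hence $\Theta=0$. ∎

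## 5. Proof of the key theorem: the martingale observable

### 5.1. The observable

Consider $\mathbb H$ with $\mathbb R_+$ fixed and $\mathbb R_-$ free. Let $\zeta_j=\sqrt{z_j}$ and $\theta_j=\arg z_j$. Set
$$x_{2j-1}=e_{2j-1}\zeta_j,\qquad x_{2j}=e_{2j}\bar\zeta_j .$$
Let $h_j=\cos(\theta_j/2)$ for a spin and $h_j=\sin(\theta_j/2)$ for a disorder. When the $|z_j|$ are distinct, define, with principal branches,
$$F(z)=\frac{\tilde\Psi(z;x)}{\mathbf s(x)}\ \prod_jh_j^{2/3}\prod_{|x_\alpha|<|x_\beta|}\Big(\frac{x_\beta+x_\alpha}{x_\beta-x_\alpha}\Big)^{1/6}.\tag{5.1}$$

Base the fundamental group at the boundary point $\infty$. Let $\gamma_j$ follow $\mathbb R_-$ to $-|z_j|$, follow the circle of that radius to $z_j$, turn counterclockwise around $z_j$, and return the same way. The product $\partial$ of the $\gamma_j$, in order of increasing modulus, is the counterclockwise boundary loop.

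Our observable is the covariant function $\Phi$ with
$$\hat\Phi(z,\rho)=F(z)\prod_{k\in\mathsf M}[\rho(\gamma_k)].$$
Since $F$ is invariant under dilations, this defines $\Phi$ in every simply connected domain with one fixed and one free arc.

**Lemma 7.** *The function $\hat\Phi$ extends analytically when the points move and $\rho$ is transported with them.*

*Proof.* It suffices to let two moduli cross. For two points of the same kind, their factors in the last product of (5.1) combine into a positive analytic function, and the $\rho(\gamma_k)$ do not change.

For a spin $z$ and a disorder $z'$, with charges $\epsilon,\epsilon'$, these factors give $\exp(\frac i3\epsilon\epsilon'\operatorname{Arg}Y)$, where
$$Y=\frac{(\zeta+\zeta')(\zeta+\bar\zeta')}{(\zeta-\zeta')(\zeta-\bar\zeta')}.$$
Let $|z|$ increase through $|z'|$.

If $\theta<\theta'$, then $\operatorname{Arg}Y$ is continuous and only the generator of the spin changes.

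If $\theta>\theta'$, then $\operatorname{Arg}Y$ jumps from $\pi$ to $-\pi$, which multiplies $F$ by $\omega^{-\epsilon\epsilon'}$. At the same time, $\gamma'$ is replaced by $\gamma\gamma'\gamma^{-1}$, which multiplies $[\rho(\gamma')]$ by $\omega^{\epsilon\epsilon'}$. ∎

### 5.2. Two ingredients

**Proposition 8.** *Evaluated in the slit domain, $\Phi$ is a local martingale for chordal SLE$(\kappa)$ from $0$ to $\infty$, until a marked point is swallowed. The same holds for the curve from $\infty$ to $0$.*

**Proposition 9.**

1. *The function $\hat\Phi$ is bounded on $s$-separated configurations.*
2. *The function $\eta^{Q^2/3}\hat\Phi(\pm1+\eta z,\rho)$ is analytic in $(\eta,z)$ up to $\eta=0$. Here $Q=Q_{\mathsf M}$ for the sign $+$, and $Q=Q_{\mathsf S}$ for the sign $-$.*
3. *Let $z_j=c+\eta\xi_j$ for $j\in J$, where $c$ is real, $c\to0$ and $\eta/c\to0$. Suppose that $\xi$ and $z_{J^c}$ stay in compact sets of configurations. Then*
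$$\hat\Phi(z,\rho)-\hat\Phi(z_J,\rho_J)\,\hat\Phi(z_{J^c},\rho_{J^c})\to0,$$
*where $\rho_J$ and $\rho_{J^c}$ are the restrictions to the corresponding generators $\gamma_j$.*

These are proved in Sections 7 and 8.

### 5.3. Fixed and free boundary conditions

By Proposition 9(1) and (2), we can define
$$\hat\Phi^{\rm fix}(z,\rho)=\lim_{\eta\downarrow0}\hat\Phi(1+\eta z,\rho),\qquad \hat\Phi^{\rm free}(z,\rho)=[\rho(\partial)]^{-1}\lim_{\eta\downarrow0}\hat\Phi(-1+\eta z,\rho).\tag{5.2}$$
These limits are bounded on separated configurations. They vanish when $3\nmid Q$, since $Q^2/3$ is then not an integer. For $n=1$ we have $F=h_1^{2/3}$, which gives the required values.

For $\rho_0$, all the brackets $[\rho_0(\gamma_k)]$ with $k\in\mathsf M$ equal $1$. When $Q_{\mathsf M}=0$, substituting $\zeta_j=1+\eta z_j/2+O(\eta^2)$ in (5.1) gives (2.1).

It remains to check Möbius invariance when $3\mid Q$. Conjugating $\rho$ by $Z$ multiplies both $\hat\Phi$ and $[\rho(\partial)]$ by $\omega^{Q_{\mathsf M}}$. Conjugating by $X$ leaves $\hat\Phi$ unchanged and multiplies $[\rho(\partial)]$ by $\omega^{-Q_{\mathsf S}}$. So the base point is irrelevant in (5.2).

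Let $\Phi(a,b)$ be the observable in $\mathbb H$ with the boundary changes at real points $a,b$, and with the factor $[\rho(\partial)]^{-1}$ included in the free case. The arc between $a$ and $b$ has the opposite type to the rest of the boundary. The map to the standard position is
$$z\mapsto\pm1+\frac{|a-b|}{b-z}.$$
Hence $\Phi(a,b)$ is smooth up to $a=b$.

By Proposition 8 and the coordinate change for SLE [SW], $\Phi(a,b)$ is killed by
$$\frac\kappa2\partial_a^2+\frac{(\kappa-6)\partial_a-2\partial_b}{a-b}+\sum_\alpha\Big(\frac{2}{w_\alpha-a}\partial_{w_\alpha}-\frac{2/15}{(w_\alpha-a)^2}\Big),\tag{5.3}$$
and by the same operator with $a$ and $b$ exchanged. On the diagonal, this forces
$$(\kappa-6)\partial_a\Phi=2\partial_b\Phi,\qquad(\kappa-6)\partial_b\Phi=2\partial_a\Phi.$$
Both derivatives therefore vanish there. The value on the diagonal does not depend on the boundary point, so $\Phi^*$ is covariant.

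### 5.4. Computation of the SLE expectation

Let $\lambda$ be a chordal SLE$(\kappa)$ from $0$ to $\infty$. Let $\lambda^\mp$ be the loop that goes from $\infty$ to $0$ along $\mathbb R_\mp$ and then follows $\lambda$. Thus $\lambda^-=\partial\cdot\lambda^+$.

**Proposition 10.** *We have*
$$\Phi_{\mathbb H}(z,\rho)=\mathbb E\Big[[\rho(\lambda^-)]\prod_U\Phi^{*(U)}_U(z\cap U,\rho|_U)\Big].$$

*Proof.* We use induction on $n$. Let $M_t$ be the local martingale of Proposition 8, and let $T$ be the first time a marked point is swallowed. By Proposition 9(1),
$$|M_t|\le C\prod_j\operatorname{crad}(z_j,U_j)^{-2/15},$$
which is integrable by (2.3). Hence $M_0=\mathbb E[M_{T-}]$.

Let $J$ index the points swallowed at time $T$. They lie in one component $U$. As $t\uparrow T$, the slit domains converge in the Carathéodory sense to $U$ when seen from $z_J$, and to $H_T$ when seen from $z_{J^c}$.

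The images of $z_J$ under $g_t-a_t$ tend to $0$, and their arguments tend to $0$ or $\pi$. Proposition 9(3) and (5.2) give
$$M_{T-}=\begin{cases}\Phi^{\rm fix}_U(z_J)\,\Phi_{H_T}(z_{J^c})&\text{if }U\text{ is on the right},\\[2pt] [\rho(\partial_J)]\,\Phi^{\rm free}_U(z_J)\,\Phi_{H_T}(z_{J^c})&\text{if }U\text{ is on the left}.\end{cases}$$
Here $\partial_J$ is the ordered product of the generators of $J$ just before time $T$. Thus $\partial=\partial_J\partial_T$, where $\partial_T$ is the boundary loop of $H_T$.

Apply the induction hypothesis in $H_T$, and let $\lambda_T^\mp$ be the corresponding loops. It remains to compare the phases.

Up to its tail to $\infty$, the loop $\lambda^\mp(\lambda_T^\mp)^{-1}$ lies in the union of $\mathbb R$ and the closed hull at time $T$, and it avoids $U$. It therefore lies in an annulus without marked points, where its homotopy class is determined by its winding number around $U$.

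- If $U$ is on the right, this number is zero for $\lambda^-$. Hence $\lambda^-\simeq\lambda_T^-$, as required.
- If $U$ is on the left, it is zero for $\lambda^+$. Hence $\lambda^-\simeq\partial_J\lambda_T^-$. When the product over components is nonzero, each free component has spin charge $0$ modulo $3$. Neither $\rho(\partial_J)$ nor $\rho(\lambda_T^-)$ then contains a power of $Z$, so $[\rho(\lambda^-)]=[\rho(\partial_J)]\,[\rho(\lambda_T^-)]$. ∎

### 5.5. Proof of Theorem 6

Only (4.1) remains. If $3\nmid Q$, both sides vanish, by the neutrality conditions on $\ell$ and on the components outside it.

Otherwise, run the exploration of Section 4.3 and consider
$$\prod_j|g_t'(z_j)|^{2/15}\;\Phi(a_t,b_t)\big(g_t(z)\big).$$
Since $\kappa-6>-2$, the processes $a_t,b_t$ are semimartingales with absolutely continuous drifts, and $a_t\ne b_t$ at almost every time. Since $\Phi(a,b)$ is smooth up to the diagonal, Itô's formula and (5.3) show that this process is a local martingale. It starts at $\Phi^*_{\mathbb H}$ and is bounded up to time $\tau$.

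At time $\tau$, apply Proposition 10 in $H_\tau$. The part of $\ell$ already drawn lies in $\overline{B(0,1/2)}$, which contains no marked point. Thus $\ell\simeq\lambda^-$ in the fixed case, and $\ell\simeq\lambda^+$ in the free case.

When the product over components is nonzero, $\rho(\ell)$ is a scalar. So $\operatorname{tr}\rho(\ell)$ equals $[\rho(\lambda^-)]$ in the fixed case, and $[\rho(\partial)]^{-1}[\rho(\lambda^-)]$ in the free case. This is (4.1). ∎

## 6. The KZ solution

Write $\partial_\alpha=\partial/\partial x_\alpha$ and $H_\alpha=1-2x_\alpha\partial_\alpha$. The algebra $\mathfrak{sl}_2$ acts on $V$ through
$$E=\sum\partial_\alpha,\qquad H=\sum H_\alpha,\qquad \sum(x_\alpha-x_\alpha^2\partial_\alpha),$$
and this action commutes with each $\Omega_{\alpha\beta}$.

### 6.1. Construction and invariance

Let $\Sigma\subset\mathbb C^{2n}$ be the set where $w_{2j-1}=w_{2j}$ for all $j$, with distinct common values. By the local form, there is a unique holomorphic $\tilde\Psi$ near $\Sigma$ that equals $\mathbf s$ on $\Sigma$.

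Continue it to each convex chamber of configurations in $\mathbb H$ with a given order of the real parts. Two adjacent chambers are joined, through either of their common walls, by a path on which one point jumps over its neighbor while all the others stay real. Along this path, the solution is holomorphic and constantly equal to $\mathbf s$, by the local form and the case $n=1$.

The continuations therefore agree across the walls. The remaining configurations have codimension two, so $\tilde\Psi$ is single-valued.

Applying a generator of $\mathfrak{sl}_2$ gives a holomorphic solution that vanishes on $\Sigma$, and hence everywhere. So $\tilde\Psi$ is $\mathfrak{sl}_2$-invariant.

On invariant vectors, $\sum_{\beta\neq\alpha}\Omega_{\alpha\beta}=-\frac32$. By (2.2), the vector fields $\sum w_\alpha^k\partial_{w_\alpha}$ with $k=0,1,2$ then kill $\tilde\Psi$. Thus $\tilde\Psi$ is Möbius invariant in $z$.

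### 6.2. The level three relation

The next relation is the classical integrability condition for conformal blocks [TK, FSV].

**Lemma 11.** *We have $(\sum w_\alpha\partial_\alpha)^4\Psi=0$ and $(\sum w_\alpha^{-1}\partial_\alpha)^4\Psi=0$.*

*Proof.* Let $E_1=\sum w_\alpha\partial_\alpha$, and let $K_\alpha$ be the operator on the right of (2.2). From $[\Omega_{\alpha\beta},\partial_\alpha]=\partial_\alpha H_\beta-H_\alpha\partial_\beta$, we obtain
$$[K_\alpha,E_1]=\partial_\alpha(H+2)-H_\alpha E .$$
The vector $E_1^k\Psi$ is killed by $E$ and has $H$-eigenvalue $2k$. Therefore
$$K_\alpha E_1^4\Psi=E_1^4K_\alpha\Psi+(2+4+6+8)\,\partial_\alpha E_1^3\Psi=5\,\partial_{w_\alpha}(E_1^4\Psi).$$
So $E_1^4\Psi$ solves (2.2). Since $E_1^4\tilde\Psi$ is holomorphic near $\Sigma$ and vanishes on it, it is zero. The second identity follows by applying the first to the configuration $-1/z$. ∎

### 6.3. Collapse of a group of points

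**Lemma 12.** *Let $z_j=c+\eta\xi_j$ for $j\in J$, with $c$ real and the other points fixed. Then $\tilde\Psi=\sum_{d\ge0}\eta^dv_d$ is holomorphic at $\eta=0$, with $v_0=\tilde\Psi(\xi)\tilde\Psi(z_{J^c})$. Every monomial of $v_d$ has degree at least $|J|-d$ in the variables $x_\alpha$ attached to $J$.*

*Proof.* Equation (2.2) gives
$$\eta\,\partial_\eta\tilde\Psi=\Big(R+\sum_{k\ge1}\eta^kB_k\Big)\tilde\Psi .$$
Decompose $V$ under the copy of $\mathfrak{sl}_2$ that acts on the variables of $J$. On the component of spin $m\in\{0,1,\dots\}$, we have $R=m(m+1)/5$. Each $B_k$ is a combination of operators $\Omega_{\alpha\beta}$ with exactly one index attached to $J$, so it changes the spin by at most one.

If the real parts are distinct and all imaginary parts are small, a circle around $\eta=0$ stays close to $\Sigma$. The monodromy is then trivial. By analytic continuation in $(\xi,z_{J^c})$, it is always trivial. Thus $\tilde\Psi$ is meromorphic in $\eta$. Its leading exponent is an eigenvalue of $R$, so it is nonnegative.

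The vector $v_0$ has spin zero, so it solves the two separate systems in $\xi$ and $z_{J^c}$. By Cauchy's formula in $\eta$, it is holomorphic up to real values of these points, where it equals $\mathbf s$. This identifies $v_0$.

Finally, $(d-R)v_d=\sum_kB_kv_{d-k}$. The operator $d-R$ is invertible on spins $m>d$. Indeed, $m(m+1)/5=d<m$ would force $m\in\{1,2,3\}$, and then $m(m+1)/5$ is not an integer. By induction, $v_d$ contains only spins at most $d$, which gives the degree bound. ∎

## 7. The martingale property

*Proof of Proposition 8.* Up to a locally constant factor,
$$F=\tilde\Psi(z;x)\prod_j\big(x_{2j-1}x_{2j}(x_{2j-1}-x_{2j})\big)^{-1/3}\ {\prod}'\Big(\frac{x_\alpha+x_\beta}{x_\alpha-x_\beta}\Big)^{1/6},$$
where the last product is over pairs of indices attached to different points. By $\mathfrak{sl}_2$-invariance, this expression changes only by a constant under $x\mapsto1/x$ and under $x\mapsto ix$.

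Set $u=1/x$, so that $w_\alpha=u_\alpha^{-2}$. Then $\Phi$ is locally a constant multiple of $\Pi(u)\Psi(w;u)$, where
$$\Pi(u)=\prod_\alpha u_\alpha^{-2/3}\prod_{\alpha<\beta}\Big(\frac{u_\alpha+u_\beta}{u_\alpha-u_\beta}\Big)^{1/6}.$$
After the map $z\mapsto-1/z$, it has the same form with $u=ix$. So one computation covers both directions.

Let $\mathcal D_k=\sum u_\alpha^k\,d/du_\alpha$, with total derivatives, and let $p_k=\sum u_\alpha^k$. By Itô's formula, we must show that $\Pi\Psi$ is killed by
$$\mathcal L=\frac{12}5\Big(\sum\partial_{w_\alpha}\Big)^2+\sum\Big(\frac2{w_\alpha}\partial_{w_\alpha}-\frac{2}{15w_\alpha^2}\Big)=\frac35\mathcal D_3^2-\mathcal D_5-\frac2{15}p_4 .$$

Let $D_k=\sum u_\alpha^k\partial_\alpha$ act on the polynomial $\Psi(w;\cdot)$, with its coefficients held constant. All expressions below are evaluated at $x=u$.

**The prefactor.** Direct differentiation gives
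$$\mathcal D_3\log\Pi=-\tfrac16p_1^2-\tfrac12p_2,\qquad \mathcal D_3^2\log\Pi=-\tfrac13p_1p_3-p_4,\qquad \mathcal D_5\log\Pi=-\tfrac13(p_1p_3+p_4).$$

**The KZ factor.** Translation invariance in $w$ and (2.2) give
$$\mathcal D_3\Psi=D_3\Psi,\qquad\mathcal D_3^2\Psi=(D_3^2+3D_5)\Psi,\qquad\mathcal D_5\Psi=D_5\Psi+\tfrac25S,$$
where $S=\sum_{\alpha<\beta}u_\alpha^2u_\beta^2\,\Omega_{\alpha\beta}\Psi$.

Taylor's formula for the exchange of two variables reads
$$\Omega_{\alpha\beta}=\tfrac12-(x_\alpha-x_\beta)(\partial_\alpha-\partial_\beta)-(x_\alpha-x_\beta)^2\partial_\alpha\partial_\beta .$$
The identity $\sum(x_\alpha^2\partial_\alpha-x_\alpha)\Psi=0$ and its image under $D_4$ give
$$D_2\Psi=p_1\Psi,\qquad D_4D_2\Psi=(p_4+p_1D_4-2D_5)\Psi.$$
Consequently,
$$S=\big(\tfrac14p_2^2-\tfrac54p_4+p_1p_3-p_2D_3-p_1D_4+2D_5+D_3^2\big)\Psi .$$

**The sum.** Collecting terms, we find
$$\Pi^{-1}\mathcal L(\Pi\Psi)=\tfrac25\big(c_4-c_2D_3+c_1D_4+\tfrac12D_3^2\big)\Psi,\tag{7.1}$$
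where
$$c_1=p_1,\qquad c_2=\tfrac12(p_1^2+p_2),\qquad c_4=\tfrac1{24}p_1^4+\tfrac14p_1^2p_2+\tfrac18p_2^2-\tfrac23p_1p_3+\tfrac14p_4 .$$
These are the coefficients of $t$, $t^2$ and $t^4$ in
$$\prod_\alpha(1+tu_\alpha+t^2u_\alpha^2)=\exp\big(p_1t+\tfrac12p_2t^2-\tfrac23p_3t^3+\tfrac14p_4t^4+\cdots\big).$$

**The level three relation.** Set $v_\alpha=u_\alpha+tu_\alpha^2$. By $\mathfrak{sl}_2$-invariance,
$$\Psi(w;v)=\prod_\alpha(1+tv_\alpha)\cdot\Psi\Big(w;\frac v{1+tv}\Big),\qquad\frac v{1+tv}=u-t^2u^3+t^3u^4+O(t^5).$$
So the right side of (7.1) is $\frac25$ times the coefficient of $t^4$ in $\Psi(w;v)$. This coefficient is $\frac1{24}(\sum w_\alpha^{-1}\partial_\alpha)^4\Psi$, which vanishes by Lemma 11. ∎

## 8. Boundary behavior of the observable

We prove Proposition 9. Individual factors of (5.1) blow up near the boundary, and the martingale equation will force the cancellations.

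### 8.1. Local charts

Take any sequence of $s$-separated configurations, and add the point $z_0=0$. For a set $K$ of indices, let $d_K$ be the diameter of $\{z_j,\bar z_j:j\in K\}$. Let $c_K=0$ if $0\in K$, and otherwise let $c_K$ be the real part of one of its points.

Start with $K=\{0,\dots,n\}$, scaled so that $d_K=1$. Pass to a subsequence along which each $(z_j-c_K)/d_K$ converges. The nonreal limits are distinct, by separation.

The *children* of $K$ are the sets of indices with a common real limit, except $\{0\}$. They are proper subsets of $K$. Repeating the construction in each child produces a finite tree.

Use the following quantities as independent variables:

- for each child $K'$ of $K$, the ratio $\tau_{K'}^2=d_{K'}/d_K$, which tends to $0$;
- for each child $K'$ not containing $0$, the position $(c_{K'}-c_K)/d_K$;
- for each $j\in K\setminus\{0\}$ that lies in no child, the position $(z_j-c_K)/d_K$ and its conjugate.

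Near the limiting values, each $w_\alpha$ and each $w_\alpha-w_\beta$ is a monomial in the $\tau_K^2$ times a nonvanishing holomorphic function. So each $x_\alpha$ is a monomial in the $\tau_K$ times such a function. The same holds for $x_\alpha\pm x_\beta$, since their product is $w_\alpha-w_\beta$.

Varying a single $\tau_K$ is a collapse as in Lemma 12. Hence $\tilde\Psi$ has no monodromy and no negative Laurent coefficients in any $\tau_K$. It is therefore holomorphic in the chart, and
$$\hat\Phi=\prod_K\tau_K^{\nu_K}\cdot(\text{an analytic function}),\qquad\nu_K\in\mathbb R.\tag{8.1}$$

### 8.2. Collapse at the origin

Let $z_j=\tau^2\xi_j$ for $j\in J$, with $\tau\to0$. The variables $x_\alpha$ attached to $J$ are of order $\tau$, and $\mathbf s(x)$ is of order $\tau^{|J|}$.

By Lemma 12, the term $\tau^{2d}v_d(x)$ is $O(\tau^{|J|+d})$. The factors of (5.1) that couple $J$ to $J^c$ tend to $1$. Hence
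$$\hat\Phi(z,\rho)\longrightarrow\hat\Phi(\xi,\rho_J)\,\hat\Phi(z_{J^c},\rho_{J^c}).\tag{8.2}$$

### 8.3. Collapse at another real point

Let $z_j=c+\eta\xi_j$ for $j\in J$, with $c\ne0$ real and one of the $\xi_j$ equal to $i$.

Suppose first that $c>0$. In (5.1), each disorder of $J$ contributes $\eta^{-1/3}$, and each pair of such disorders contributes $\eta^{-2\epsilon_k\epsilon_l/3}$. After these powers are removed, the product is analytic at $\eta=0$. For $c<0$, the same holds with spins in place of disorders.

Thus $\eta^{Q^2/3}\hat\Phi$ is analytic, where $Q$ is the corresponding total charge of $J$. This proves Proposition 9(2).

Let $\eta^\nu f(c,\xi,z_{J^c})$ be the first term of the expansion that is not identically zero. Then $\nu\in\frac13\mathbb Z$. We claim that $\nu\ge0$.

The Loewner vector field moves the coordinates according to
$$\dot c=2/c+O(\eta^2),\qquad\dot\eta=-2\eta/c^2+O(\eta^3),\qquad\dot\xi=O(\eta).$$
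The leading order of $\mathcal L\Phi=0$ is therefore
$$\Big[\frac{12}5(\partial_c+\mathcal L_1)^2+\frac2c\partial_c-\frac{2\nu}{c^2}+\mathcal L_2\Big]f=0,$$
where $\mathcal L_1,\mathcal L_2$ act on $z_{J^c}$ and do not depend on $c$.

Apply (8.1) to the nested sets $J\subset J\cup\{0\}$. It shows that, near $c=0$, the function $f$ is $|c|^k$ times a convergent series in $|c|^{1/2}$ with nonzero leading term, for some real $k$. The most singular terms of the equation give
$$\nu=\tfrac65k^2-\tfrac15k\ge-\tfrac1{120}.$$
Since $\nu\in\frac13\mathbb Z$, we conclude that $\nu\ge0$.

### 8.4. Conclusion

Choose the exponents $\nu_K$ in (8.1) as large as possible. If one were negative, $\hat\Phi$ would blow up as $\tau_K\to0$, with the other variables fixed at generic values. Sections 8.2 and 8.3 exclude this.

Hence $\hat\Phi$ is continuous up to $\tau_K=0$ in every chart. Every sequence of separated configurations has a subsequence in one chart, and there are finitely many admissible $\rho$. This proves Proposition 9(1).

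For part (3), use the chart with $J\subset J\cup\{0\}$. Both terms are continuous there, and they agree on $\{\tau_{J\cup\{0\}}=0\}$ by (8.2). ∎

## 9. From FK expectations to CLE expectations

We prove Proposition 4. It suffices to treat the fixed case with $\rho=\rho_0$. A scalar character multiplies $W_N$ by a constant. The free case follows by complex conjugation and the automorphism $(Z,X)\mapsto(X^{-1},Z)$, which exchanges spins and disorders.

For a spin $z_j$, let $\mathcal A_j(N,R)$ be the event that an open cluster reaches $\partial B(z_j,R)$ and either contains $z_j$ or has a hole around $z_j$ contained in $N_j$. For a disorder, use dual clusters. These events are monotone. We also allow empty $N_j$, which corresponds to $W_0$.

A loop around a single marked point has trace zero. So if the disks $B(z_j,R_j)\supset N_j$ are disjoint and inside the domain,
$$|W_N|\le\prod_j\mathbf 1_{\mathcal A_j(N,R_j)}.\tag{9.1}$$
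The same bound holds with any factors omitted.

### 9.1. Convergence with a fixed cutoff

We pass from the plane to a domain by conditioning on a surrounding loop. This device, including the use of self-duality to fix its type, appears in [Pe].

Call a set *generic* if almost surely no relevant CLE loop touches its boundary without crossing it. In a strictly increasing one-parameter family, all but countably many sets are generic.

**Lemma 13.** *For small generic $N$, we have $\mathbb E_{\Omega_\delta}[W_N]\to\mathbb E^{\rm fix}_\Omega[W_N]$. The probabilities of intersections of events $\mathcal A_j$, with generic radii, also converge. So does the probability that the outermost loop around $z_1$ meets a generic disk centered at $z_1$.*

*Proof.* All these quantities are functions of the following finite data, for the large loops that surround a marked point: their homotopy classes, their nesting order, and their position relative to the given sets.

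Take generic Jordan domains $V_1\Subset V_2$ containing the marked points. In the full plane, let $\ell_\delta$ be the outermost loop around $z_1$ contained in $V_2$. Condition on the event that it avoids $\overline{V_1}$ and has its primal side inside. By (R1), this event has probability bounded below. Inside $\ell_\delta$, the configuration is a wired FK model.

Use an almost sure coupling in (R2). Homotopy classes are stable, because no limiting loop meets a marked point. The nesting order is also stable: a deeper CLE loop has a point where the shallower loop has nonzero winding number, and this persists under approximation.

Duality followed by a half-mesh shift preserves the law and the limiting loops, and exchanges the two types. So the type of $\ell_\delta$ is asymptotically fair and independent of these data.

By (R3), the data inside $\ell_\delta$ thus converge to those of a CLE in a random domain between $V_1$ and $V_2$. If $V_1,V_2\to\Omega$, the conformal maps onto these domains converge locally uniformly to the identity. By local finiteness, the data then converge to those of a CLE in $\Omega$.

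Carry out this construction once inside $\Omega$ and once outside $\overline\Omega$. Comparison of boundary conditions gives a coupling
$$\varpi^{\rm out}\le\varpi\le\varpi^{\rm in},$$
where $\varpi$ is the configuration in $\Omega_\delta$. A monotone event determined by our data has asymptotically the same probability for the two extreme configurations. Its three indicators therefore agree with probability tending to one. This proves the last two assertions.

The event $\{W_N\ne0\}$ is the intersection of two monotone events:

- each spin lies in, or in a hole contained in $N_j$ of, an open cluster that leaves $N_j$, and with the charges placed on these clusters every cluster away from the boundary is neutral;
- the same holds for disorders and dual clusters, all of which must be neutral.

On this intersection, the proof of Lemma 3 expresses $W_N$ through the colors of these clusters near the spins. A compatible coloring for a larger configuration restricts to one for a smaller configuration. So two ordered configurations with $W_N\ne0$ have the same value of $W_N$. The first assertion follows. ∎

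### 9.2. Removing the cutoff

The next argument is Kesten's ratio limit method [Kes]. It was applied to scaling limits in [GPS, Cam, CF].

For a circuit $\Gamma$ around $0$, let $u_N(\Gamma)$ be the probability, under the wired measure $\phi_\Gamma$ inside $\Gamma$, that every loop around $0$ lies in the convex set $N$. Write $u_0$ when $N$ is empty.

**Lemma 14.** *Let $N\subset B(0,r)$ with $r\ge\delta$. The oscillation of $\log(u_0/u_N)$ over the circuits surrounding $B(0,Lr)$ tends to $0$ as $L\to\infty$, uniformly in $N$, $r$ and $\delta$.*

*Proof.* Let $t\ge r$ and $R=Mt$, with $M$ large, and let $\Gamma$ surround $B(0,8R)$. Let $\Gamma'$ be the outermost open circuit around $B(0,t)$ in $B(0,R)$. Set
$$K(\Gamma,\gamma)=\phi_\Gamma[\Gamma'=\gamma,\ \gamma\leftrightarrow\Gamma].$$
The events defining $u_0$ and $u_N$ are increasing. For either function $u$, the FKG inequality, (R1) and the Markov property give
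$$(1-CM^{-c})\,u(\Gamma)\le\sum_\gamma K(\Gamma,\gamma)u(\gamma)\le u(\Gamma).$$

With constants independent of $M$, we also have
$$K(\Gamma,\gamma)\asymp\phi_\Gamma[\partial B(0,4R)\leftrightarrow\Gamma]\cdot\phi_{\delta\mathbb Z^2}[\Gamma'=\gamma,\ \gamma\leftrightarrow\partial B(0,2R)].$$
The upper bound is the mixing estimate in (R1). For the lower bound, first impose both events on the right, using mixing again, and condition on the edges in $B(0,R)$. Both events are increasing in the other edges. By FKG and (R1), we can join the two paths at constant cost, using two circuits and a radial crossing in $B(0,8R)\setminus B(0,R)$.

Let $\operatorname{osc}(t)$ be the oscillation over circuits surrounding $B(0,t)$. Birkhoff's contraction for positive kernels gives, for a universal $\vartheta<1$,
$$\operatorname{osc}(8Mt)\le\min\{C,\ \vartheta\operatorname{osc}(t)\}+CM^{-c}.$$
Iterate, and then let $M\to\infty$. ∎

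Let $p_\delta(N_j)$ be $u_{N_j-z_j}$ evaluated at the boundary of the discrete unit disk. It equals $m_\delta$ when $N_j$ is empty. By duality, the same normalization serves for disorders.

Fix a small $R$, and suppose that $N_j\subset B(z_j,r)$ with $r$ much smaller. By (R1), the event $\mathcal A_j(N,R)$ has probability at most $C_R\,p_\delta(N_j)$, conditionally on the edges outside $B(z_j,2R)$. Hence (9.1) gives
$$\mathbb E_{\Omega_\delta}|W_N|\le C\prod_jp_\delta(N_j).$$

Let $\mathcal O$ be the event that each annulus $B(z_j,R)\setminus B(z_j,\sqrt r)$ contains a surrounding circuit, open for a spin and dual for a disorder. Applying FKG in each disk separately gives
$$\mathbb E_{\Omega_\delta}\big[|W_N|;\mathcal O^c\big]\le Cr^c\prod_jp_\delta(N_j).$$

On $\mathcal O$, condition on the outermost such circuits $\Gamma_j$ and on the edges outside them. The conditional expectation of $W_N$ is $W'\prod_ju_{N_j}(\Gamma_j)$. Here $W'$ is the product of traces over the outside loops, which does not depend on $N$.

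These statements also hold for $W_0$. Lemma 14 therefore yields
$$\lim_{r\to0}\ \limsup_{\delta\to0}\ \left|\frac{\mathbb E_{\Omega_\delta}[W_0]}{m_\delta^n}-\frac{\mathbb E_{\Omega_\delta}[W_N]}{\prod_jp_\delta(N_j)}\right|=0.\tag{9.2}$$

### 9.3. Proof of Proposition 4

**Existence of the limits.** For generic $N$, Lemma 13 shows that the second ratio in (9.2) converges to $\mathbb E^{\rm fix}_\Omega[W_N]/\prod p(N_j)$, where $p(N_j)>0$ is the corresponding CLE probability.

The first ratio does not depend on $N$. So it has a limit $G^{\rm fix}_\Omega$, and the continuum ratio tends to the same limit as $N$ shrinks. For increasing families of open neighborhoods, left continuity removes the restriction to generic sets.

**Regular variation.** Take one spin at the center of a disk of radius $t$. We find that $p(r/t)/p(r)$ converges for every $t>0$, so the monotone function $p$ is regularly varying.

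Let $p'(r)$ be the probability that the outermost loop around $0$ meets $B(0,r)$. Adding an open circuit by FKG and (R1), and then using Lemma 13, gives $p(r)\le p'(r)\le Cp(3r)$. By (R3), the index is $2/15$.

**Covariance.** For a conformal map $\psi$ and small $r$, the set $N_j=\psi(B(z_j,r))$ is convex. It lies between disks of radii $(1\pm o(1))|\psi'(z_j)|r$. Thus
$$p(N_j)/p(r)\to|\psi'(z_j)|^{2/15}.$$
The conformal invariance of CLE now gives covariance, and extends assertion (1) to every simply connected domain.

**The upper bound.** Use (9.1) for the indices with $2r\le R_j$, decreasing the $R_j$ slightly. Given the edges outside $B(z_j,R_j)$, the probability of $\mathcal A_j$ is at most its probability with wired boundary conditions, or free ones for a disorder.

Lemma 13 passes the resulting product bound to CLE in Jordan domains. Exhaustion by Jordan subdomains gives the general case, and the factor $2$ absorbs the changes of radii. This proves assertion (3). ∎
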